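# Sikorski's extension theorem is equivalent to the axiom of choice

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove in ZF that the injectivity of complete Boolean algebras implies the axiom of choice. The proof uses a method for extracting finite sets from covering spaces. The same method shows that the Hahn–Banach–Kantorovich theorem implies choice, and that if choice fails then some forcing makes both choice for pairs and the Hahn–Banach theorem fail. A separate short argument shows that the Krein–Milman theorem alone implies choice.

## 1. Introduction

We work in ZF. Vector spaces are real, and $F$ denotes a Dedekind complete vector lattice. The following are classical consequences of the axiom of choice (AC).

- **SET** (Sikorski [19]). A homomorphism from a subalgebra of a Boolean algebra $C$ into a complete Boolean algebra extends to $C$.
- **HBK** (Hahn–Banach–Kantorovich). If $P:E\to F$ is sublinear, every linear operator dominated by $P$ on a subspace of $E$ extends to a linear operator $E\to F$ dominated by $P$.
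- **KE** (Kantorovich). A positive operator from a majorizing subspace of a vector lattice $E$ into $F$ extends to a positive operator $E\to F$.
- **NG** (Nachbin–Goodner, lattice form). If $F$ has a strong unit and carries the order-unit norm, every bounded operator from a subspace of a normed space into $F$ has an extension of the same norm.
- **KM** (Krein–Milman). Every nonempty compact convex subset of a Hausdorff locally convex space has an extreme point.

Write BPI for the Boolean prime ideal theorem, HB for the case $F=\mathbb R$ of HBK, and $\mathrm{AC}_2$ for choice from families of two-element sets. A *multiple choice function* for $(X_i)_{i\in I}$ assigns to each $i$ a nonempty finite subset of $X_i$. The axiom MC says that every family of nonempty sets has one.

### Previously known results

The question of the strength of SET goes back to Luxemburg [13]. SET implies BPI, and BPI is strictly weaker than AC [8]. The best previous result is due to Bell [1]: SET implies that BPI holds in every Boolean-valued extension. Monro [15] had shown that forcing can destroy BPI, so BPI does not imply SET. Bell records the question whether SET implies AC as open, and has suggested SET as a possible natural statement strictly between BPI and AC [2].

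HB follows from BPI [12] and is strictly weaker [18]. HBK contains HB, but I know of no earlier derivation of AC from HBK, KE or NG. For KM, the best previous result I know is that of Bell and Fremlin [3]: KM *together with* BPI implies AC.

Two other old reversal problems were settled recently. Niemiro [17] derived AC from the Nielsen–Schreier theorem, and Guo [7] derived it from the existence of bases over a fixed field. We use neither result.

### New results

**Theorem A.** *SET is equivalent to AC. This also holds without Foundation and in set theory with atoms.*

**Theorem B.** *Each of HBK, KE and NG is equivalent to AC.*

**Theorem C.** *If AC fails, there is a set forcing which forces that both $\mathrm{AC}_2$ and HB fail. Hence, for each of $\mathrm{AC}_2$, HB and BPI, the assertion that it holds in every set-generic extension is equivalent to AC.*

**Theorem D.** *KM is equivalent to AC.*

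Theorem C shows that Bell's consequence of SET is already as strong as AC. It also shows that BPI can be made to fail by forcing over every model of ZF + ¬AC, whereas Monro's argument concerned a particular model.

### The method

Swan [20, §7] observes that in homotopy type theory a choice made uniformly over a type of structures is automatically equivariant. He refutes the untruncated Nielsen–Schreier theorem by exhibiting a double cover and an involution that fixes none of the possible choices. In [20, §6], finite supports play a similar role.

Our argument resembles this one and works in an arbitrary model of ZF. For a group $\Gamma$ and a nonempty set $X$, the covering
$$\Gamma^X\longrightarrow \Gamma^X/\Gamma$$
is analogous to the universal cover of the classifying space of $\Gamma$. We prove that an open set moved off itself by a deck transformation *defines a nonempty finite subset of $X$*. The extension theorems above supply such open sets for a whole family of sets $X$ at once, and MC follows. This proves Theorems A–C. Theorem D uses a sign symmetry but not the coverings.

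### Quoted facts

Besides the classical implications from AC and the forcing theorem for ZF, we use the following.

**(F1)** In ZF, MC implies AC. So does the statement that every linearly ordered set can be well-ordered (H. Rubin; Felgner and Jech [5]; see [9, Theorem 9.1]).

**(F2)** BPI implies that every set can be linearly ordered [9, §2.3]. The proof does not use Foundation and allows atoms.

**(F3)** Every Archimedean vector lattice $L$ is a vector sublattice of a Dedekind complete vector lattice $\widehat L$ in which each element is the supremum of the members of $L$ below it and the infimum of those above it [14, §32].

The construction in (F3) uses no choice. Write $A^u$ and $A^l$ for the sets of upper and lower bounds of $A\subseteq L$. Then $\widehat L$ consists of the nonempty sets $A$ that are bounded above and satisfy $A=A^{ul}$, ordered by inclusion. The sum of $A$ and $B$ is $(A+B)^{ul}$, and the negative of $A$ is $-A^u$.

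## 2. Broken symmetry defines a finite set

The first lemma is a canonical form of the sunflower argument of Erdős and Rado [4]. For an earlier use of sunflowers in forcing without choice, see [10].

Let $\mathcal F$ be a nonempty set of finite sets. Call a finite set $k$ a *kernel* of $\mathcal F$ if
$$\text{for every finite set }S\text{ there is }a\in\mathcal F\text{ with }a\cap S\subseteq k .$$
Every member of $\mathcal F$ is a kernel, and every finite superset of a kernel is a kernel.

**Lemma 2.1.** *There are only finitely many kernels of least size. Their union $K(\mathcal F)$ is therefore a kernel.*

*Proof.* Let $m$ be the least size of a kernel, and suppose the set $\mathcal K$ of kernels of size $m$ is infinite. Consider the sets contained in infinitely many members of $\mathcal K$. The empty set is one, and each has size less than $m$. Let $c$ be one of greatest size.

Let $S$ be finite. For each $s\in S\setminus c$, only finitely many members of $\mathcal K$ contain $c\cup\{s\}$. So some $k\in\mathcal K$ contains $c$ and no point of $S\setminus c$. Take $a\in\mathcal F$ with $a\cap S\subseteq k$. Then $a\cap S\subseteq k\cap S\subseteq c$. Thus $c$ is a kernel of size less than $m$, a contradiction. ∎

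Fix a finite or countable group $\Gamma$ with an enumeration. Let $\operatorname{Fn}(Z,\Gamma)$ be the set of finite partial functions from $Z$ to $\Gamma$, called *conditions*. For $X\subseteq Z$ and $\gamma\in\Gamma$, let $\gamma\cdot_Xp$ be obtained from $p$ by multiplying its values on $X$ on the left by $\gamma$ and leaving its other values unchanged. When $X=Z$ we write $\gamma p$.

Call $D\subseteq\operatorname{Fn}(Z,\Gamma)$ *displaceable at $X$* if:

- **(D1)** $D\neq\varnothing$;
- **(D2)** whenever $p\in D$ and $p\subseteq q\in\operatorname{Fn}(Z,\Gamma)$, we have $q\in D$;
- **(D3)** for some $\gamma\in\Gamma$, there is no $p$ with both $p\in D$ and $\gamma\cdot_Xp\in D$.

**Proposition 2.2.** *There is an explicitly defined operation assigning to each nonempty $D\subseteq\operatorname{Fn}(Z,\Gamma)$ a finite set $N(D)\subseteq Z$, such that $N(D)\cap X\ne\varnothing$ whenever $D$ is displaceable at $X$.*

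*Proof.* Let $n$ be least such that some member of $D$ takes all its values among the first $n$ elements of $\Gamma$. Let $D'$ be the set of all such members, and put
$$N=N(D)=K(\{\operatorname{dom}p:p\in D'\}).$$
The intersection of a kernel with $Z$ is a kernel, so $N\subseteq Z$.

Let $M=(n+1)^{|N|}$. Since $N$ is a kernel, we can successively pick $p_0,\dots,p_M\in D'$ with
$$\operatorname{dom}p_l\cap\bigcup_{k<l}\operatorname{dom}p_k\subseteq N .$$
This takes only finitely many choices. There are at most $M$ possible restrictions to $N$, so two terms of the sequence, say $p$ and $q$, have the same restriction. Their common domain lies in $N$, and they agree on it.

Suppose $D$ is displaceable at $X$, with witness $\gamma$, and $N\cap X=\varnothing$. Then the common domain of $p$ and $q$ misses $X$, so
$$r=p\cup(\gamma^{-1}\cdot_Xq)$$
is a function. We have $r\supseteq p$ and $\gamma\cdot_Xr\supseteq q$. By (D2), both $r$ and $\gamma\cdot_Xr$ lie in $D$. This contradicts (D3). ∎

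**Corollary 2.3.** *Suppose $X_i\subseteq Z_i$ for $i\in I$, and there is a function $i\mapsto D_i$ with $D_i\subseteq\operatorname{Fn}(Z_i,\Gamma)$ displaceable at $X_i$. Then $i\mapsto N(D_i)\cap X_i$ is a multiple choice function for $(X_i)_{i\in I}$.* ∎

**Notation for Sections 3–5.** Fix a nonempty family $(X_i)_{i\in I}$ of nonempty sets. Replacing $X_i$ by $\{i\}\times X_i$, we assume that they are pairwise disjoint.

Give $\Gamma$ the discrete topology and $\Omega_i=\Gamma^{X_i}$ the product topology. Let $\Omega$ be the topological disjoint union of the $\Omega_i$. The group acts on $\Omega$ by $(\gamma t)(x)=\gamma\,t(x)$. For a nonempty condition $p\in\operatorname{Fn}(X_i,\Gamma)$, put
$$[p]=\{t\in\Omega_i:p\subseteq t\}.$$
These sets form a clopen base of $\Omega$. Each is nonempty, since $p$ can be extended by the identity element. We have $\gamma[p]=[\gamma p]$, and for fixed nonempty $p$ the sets $[\gamma p]$, $\gamma\in\Gamma$, are pairwise disjoint.

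## 3. Proof of Theorem A

Assume SET and take $\Gamma=\{\pm1\}$. Let $C$ be the Boolean algebra of regular open subsets of $\Omega$. It is complete in ZF: the join of a family is the interior of the closure of its union. Finite meets are intersections, and the clopen sets form a subalgebra.

The homeomorphism $t\mapsto -t$ induces an automorphism of $C$. Automorphisms preserve all joins, so its fixed points form a complete subalgebra $B$. By SET, the identity of $B$ extends to a homomorphism $\rho:C\to B$.

For a nonempty condition $p$, let $W_p=[p]\cup[-p]\in B$. If $q\supseteq p$, then $[q]=[p]\cap W_q$, and so
$$\rho([q])=\rho([p])\cap W_q. \tag{1}$$
Define
$$D_i=\{p\in\operatorname{Fn}(X_i,\Gamma): p\ne\varnothing,\ \rho([p])=W_p\}.$$
We check that $D_i$ is displaceable at $X_i$.

**(D1)** Take any nonempty condition $p$ on $X_i$. We have $\rho([p])\vee\rho([-p])=W_p\neq\varnothing$. Replacing $p$ by $-p$ if necessary, assume $\rho([p])\ne\varnothing$. This is an invariant open subset of $W_p$, so it meets $[p]$. It therefore contains $[q]$ for some $q\supseteq p$, and by invariance it contains $W_q$. By (1), $q\in D_i$.

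**(D2)** If $p\in D_i$ and $q\supseteq p$, then (1) gives $\rho([q])=W_p\cap W_q=W_q$.

**(D3)** We have $\rho([p])\cap\rho([-p])=\varnothing$ and $W_p=W_{-p}\ne\varnothing$. So $p$ and $-p$ are not both in $D_i$.

The function $i\mapsto D_i$ is defined from the single homomorphism $\rho$. Corollary 2.3, with $Z_i=X_i$, gives a multiple choice function.

SET also implies BPI, by extending the identity of the subalgebra $\{0,1\}$. By (F2), we may linearly order $\bigcup_iX_i$. Taking the least element of each selected finite set gives a choice function. Foundation was not used, and atoms cause no difficulty. ∎

## 4. Proof of Theorem B

A linear operator can average over the two sheets of a double cover, so we now use a nonamenable group. The idea of playing the Hahn–Banach theorem against a nonamenable action is due to Foreman–Wehrung and Pawlikowski [6].

For this section and the next, let
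$$\Gamma=\langle s_1,s_2,s_3\mid s_1^2=s_2^2=s_3^2=1\rangle .$$
Its elements are the words in $s_1,s_2,s_3$ with no two adjacent letters equal. Let $A_j$ be the set of such words ending in $s_j$. Then
$$A_1,A_2,A_3\text{ are pairwise disjoint},\qquad A_js_j=\Gamma\setminus A_j. \tag{2}$$

Let $E$ be the vector lattice of bounded continuous real functions on $\Omega$. Let $L$ be the vector sublattice of $\Gamma$-invariant functions. It is Archimedean and contains the constants. Put $F=\widehat L$, as in (F3).

**Lemma 4.1.** *Each of HBK, KE and NG yields a positive linear operator $T:E\to F$ with $Tg=g$ for all $g\in L$.*

*Proof.* For KE this is immediate, since $L$ contains the constants and so majorizes $E$.

For HBK, put $P(f)=\inf\{g\in L:g\ge f\}$, with the infimum taken in $F$. The set is nonempty and bounded below because $f$ is bounded. The map $P$ is sublinear and is the identity on $L$. Extend the inclusion $L\to F$ to a linear $T\le P$. If $f\ge0$, then $T(-f)\le P(-f)\le0$.

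For NG, the constant $1$ is a strong unit of $F$, and the inclusion $L\to F$ is isometric for the supremum norm on $L$. Extend it to an operator $T$ of norm one on $E$. If $0\le f\le1$, then $1-Tf=T(1-f)\le1$, so $Tf\ge0$. Positivity follows by scaling. ∎

Fix such a $T$. For a nonempty condition $p$ on $X_i$, define indicator functions
$$w_p=\mathbf 1_{\bigcup_{\gamma\in\Gamma}[\gamma p]},\qquad a_{j,p}=\mathbf 1_{\bigcup_{\gamma\in A_j}[\gamma p]} .$$
They vanish outside $\Omega_i$, and on $\Omega_i$ they depend only on the coordinates in $\operatorname{dom}p$. Thus $a_{j,p}\in E$ and $0\neq w_p\in L$. By (2),
$$a_{1,p}+a_{2,p}+a_{3,p}\le w_p,\qquad a_{j,p}+a_{j,s_jp}=w_p=w_{s_jp}. \tag{3}$$
Define
$$D_{i,j}=\{p\in\operatorname{Fn}(X_i,\Gamma):p\ne\varnothing,\ Ta_{j,p}\le\tfrac25w_p\}.$$

**Lemma 4.2.** *Let $p\subseteq q$ be nonempty conditions on $X_i$. Suppose $g\in L$ satisfies $Ta_{j,p}\le g$, and $g\le\frac25$ on $[q]$. Then $q\in D_{i,j}$.*

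*Proof.* We have $a_{j,q}\le a_{j,p}$ and $a_{j,q}\le w_q$. Applying $T$ gives $Ta_{j,q}\le g\wedge w_q$. This meet is computed pointwise, since $L$ is a sublattice of $F$. By invariance, $g\le\frac25$ wherever $w_q=1$. Hence $g\wedge w_q\le\frac25w_q$. ∎

Each $D_{i,j}$ satisfies (D2), by Lemma 4.2 with $g=\frac25w_p$. It satisfies (D3) with $\gamma=s_j$: if both $p$ and $s_jp$ belonged to it, then (3) would give $w_p=Tw_p\le\frac45w_p$.

We claim that for each $i$, some $D_{i,j}$ is nonempty. Suppose all three are empty, and take a nonempty condition $p$ on $X_i$. Fix $j$, and let $g\in L$ satisfy $g\ge Ta_{j,p}$. Then $g\ge0$.

If $g(t)<\frac25$ for some $t\in[p]$, continuity gives $q\supseteq p$ with $g\le\frac25$ on $[q]$. Lemma 4.2 then puts $q$ in $D_{i,j}$, which is impossible. So $g\ge\frac25$ on $[p]$, and by invariance $g\ge\frac25w_p$.

By (F3), $Ta_{j,p}$ is the infimum of all such $g$. Hence $Ta_{j,p}\ge\frac25w_p$. Summing over $j$ and using (3) gives $\frac65w_p\le w_p$, a contradiction. This proves the claim.

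Let $D_i=D_{i,j}$ for the least $j$ for which this set is nonempty. Corollary 2.3 gives a multiple choice function. The family was arbitrary, so MC holds, and AC follows by (F1). ∎

## 5. Proof of Theorem C

Assume AC fails. By (F1), we may take $(X_i)_{i\in I}$ to have no multiple choice function. Put $Z=\bigcup_iX_i$, and write $\gamma\cdot_ip$ for $\gamma\cdot_{X_i}p$.

For $p,p'\in\operatorname{Fn}(Z,\Gamma)$, write $p\sim p'$ if $p'$ is obtained from $p$ by finitely many operations of the form $\gamma\cdot_i$. Let $\mathbb Q$ be $\operatorname{Fn}(Z,\Gamma)$ with the preorder
$$q\preceq p\iff q\supseteq p'\text{ for some }p'\sim p .$$
Conditions related by $\sim$ are equivalent in this preorder, so they force the same statements.

Let $G$ be a generic filter on $\mathbb Q$. It is closed under $\sim$ and under restriction. In $V[G]$, define
$$T_i=\{t:X_i\to\Gamma\ :\ \text{every finite restriction of $t$ lies in }G\}.$$

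**Each $T_i$ is a single free $\Gamma$-orbit.** Fix $x\in X_i$ and $\gamma\in\Gamma$, and let $S\subseteq X_i$ be finite with $x\in S$. By density and the closure properties, $G$ contains a condition with domain $S$ and value $\gamma$ at $x$. It contains only one, because two $\preceq$-compatible conditions with domain $S$ differ by left multiplication by a single element of $\Gamma$. These conditions cohere as $S$ varies. So there is exactly one $t\in T_i$ with $t(x)=\gamma$. Since $T_i$ is closed under left multiplication, the assertion follows.

In particular, if $p\in G$ and $\operatorname{dom}p$ meets $X_i$, there is a unique $t_{i,p}\in T_i$ extending $p\restriction X_i$. Moreover,
$$t_{i,q}=t_{i,p}\quad\text{if }p\subseteq q\in G,\qquad\qquad t_{i,\gamma\cdot_ip}=\gamma\,t_{i,p}. \tag{4}$$

The next proposition is our counterpart of Swan's automatic equivariance.

**Proposition 5.1.** *$\mathbb Q$ forces that every function $h:\bigcup_iT_i\to\mathcal P(\omega)$ is constant on some $T_i$.*

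*Proof.* Otherwise there are a condition $p_0$ and a name $\dot h$ such that $p_0$ forces $\dot h$ to be such a function and to be nonconstant on every $T_i$.

Work in $V$. For $i\in I$, $\gamma\in\Gamma$ and $n\in\omega$, let $D_{i,\gamma,n}$ be the set of $p\preceq p_0$ such that $\operatorname{dom}p$ meets $X_i$ and
$$p\Vdash\ n\in\dot h(t_{i,p})\setminus\dot h(\gamma\,t_{i,p}).$$
Here $t_{i,p}$ stands for its definition from the generic filter, so no further names are chosen.

By the first part of (4), this set satisfies (D2). It also satisfies (D3) at $X_i$, with witness $\gamma$. Indeed, suppose it contained both $p$ and $\gamma\cdot_ip$. The first forces $n\notin\dot h(\gamma t_{i,p})$. By (4), the second forces $n\in\dot h(\gamma t_{i,p})$. But the two conditions are equivalent.

For each $i$, some $D_{i,\gamma,n}$ is nonempty. To see this, consider a generic $G$ containing $p_0$, and let $h$ be the value of $\dot h$. There are $t\in T_i$, $\gamma$ and $n$ with $n\in h(t)\setminus h(\gamma t)$. Let $r\in G$ be the restriction of $t$ to one point, so that $t=t_{i,r}$. Some $p\in G$ below both $p_0$ and $r$ forces
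$$n\in\dot h(t_{i,r})\setminus\dot h(\gamma\,t_{i,r}).$$
Replacing $p$ by an equivalent condition, we may assume $p\supseteq r$. Then $p\in D_{i,\gamma,n}$ by (4).

Let $D_i$ be the first nonempty $D_{i,\gamma,n}$ in a fixed enumeration of $\Gamma\times\omega$. Corollary 2.3, with $Z_i=Z$, gives a multiple choice function in $V$. This is a contradiction. ∎

We now work in $V[G]$.

**$\mathrm{AC}_2$ fails.** Let $\Gamma^+$ be the index-two subgroup of words of even length. Each $T_i$ splits into two $\Gamma^+$-orbits. Suppose one orbit could be chosen for every $i$. Put $h(t)=\{0\}$ on the chosen orbits and $h(t)=\varnothing$ on the others. Then $h$ is constant on no $T_i$, contradicting Proposition 5.1.

**HB fails.** On the algebraic direct sum $\bigoplus_i\ell^\infty(T_i)$, consider the sublinear functional $(f_i)\mapsto\sum_i\sup f_i$. HB would give a linear functional $\varphi$ dominated by it. On the $i$-th summand we then have $\inf f\le\varphi(f)\le\sup f$. So $\mu_i(S)=\varphi(\mathbf 1_S)$ defines a finitely additive probability measure on all subsets of $T_i$. For $t\in T_i$, put
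$$h(t)=\{j\in\{1,2,3\}:\mu_i(A_jt)<\tfrac12\}.$$
The three sets $A_jt$ are disjoint, so $h(t)$ contains some $j$. By (2), $A_js_jt$ is the complement of $A_jt$ in $T_i$, so $j\notin h(s_jt)$. Again $h$ is constant on no $T_i$, a contradiction.

This proves the first assertion of Theorem C. The second follows because BPI implies $\mathrm{AC}_2$ by (F2), forcing preserves AC, and AC implies all three principles. ∎

## 6. Proof of Theorem D

Assume KM and let $X$ be a linearly ordered set. By (F1), it suffices to well-order $X$.

By Hartogs' theorem, there is an ordinal $\kappa$ that does not inject into $X\times\omega$. Give $\mathbb R^{\kappa\times X}$ the product topology, which is Hausdorff and locally convex. Put
$$C=\Big\{a\in\mathbb R^{\kappa\times X}:\ \sum_{x}|a(\alpha,x)|\le1\text{ for all }\alpha,\quad\sum_\alpha|a(\alpha,x)|\le1\text{ for all }x\Big\},$$
where the sums are suprema of finite partial sums. This set is nonempty, convex and closed.

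We first prove in ZF that $C$ is compact, in the open-cover sense. Step 1 is Loeb's argument [11]. For related compactness results over linearly ordered index sets, see Morillon [16].

**Step 1: a compact power.** Let $Y=X\cup\{\infty\}$, where the open sets are the subsets of $X$ and the cofinite sets. This space is compact. A nonempty closed subset either contains $\infty$ or is a finite subset of $X$. It therefore has a distinguished point: $\infty$ in the first case and its least element in the second.

We claim that $Y^\lambda$ is compact for every ordinal $\lambda$. It suffices to find a cluster point of a given proper filter $\mathcal G_0$ on $Y^\lambda$. Write $\pi_\xi$ for the coordinate projections. Define increasing proper filters $\mathcal G_\xi$ for $\xi\le\lambda$, taking unions at limits. Given $\mathcal G_\xi$ with $\xi<\lambda$, the closed set
$$\bigcap_{H\in\mathcal G_\xi}\overline{\pi_\xi[H]}$$
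is nonempty by compactness of $Y$. Let $y_\xi$ be its distinguished point. Let $\mathcal G_{\xi+1}$ be generated by $\mathcal G_\xi$ and the sets $\pi_\xi^{-1}[U]$, where $U$ is a neighbourhood of $y_\xi$. This filter is proper by the definition of $y_\xi$.

The filter $\mathcal G_\lambda$ contains every neighbourhood of $(y_\xi)_{\xi<\lambda}$. So this point is a cluster point of $\mathcal G_0$.

**Step 2: $C$ is compact.** Let $\Lambda$ be the set of tuples $(\alpha,\varepsilon,n,k)$ with $\alpha<\kappa$, $\varepsilon=\pm1$, $1\le n<\omega$ and $k<2^n$. It is well-orderable, so $Y^\Lambda$ is compact.

For $u\in Y^\Lambda$ and $x\in X$, let $\chi_{\alpha,\varepsilon,n,x}(u)$ be $1$ if $u(\alpha,\varepsilon,n,k)=x$ for some $k<2^n$, and $0$ otherwise. This is continuous in $u$, because $\{x\}$ is clopen in $Y$. Define
$$\Phi(u)(\alpha,x)=\sum_{n\ge1}\ \sum_{\varepsilon=\pm1}\varepsilon\,2^{-n}\chi_{\alpha,\varepsilon,n,x}(u).$$
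The series converges uniformly, so $\Phi:Y^\Lambda\to\mathbb R^{\kappa\times X}$ is continuous.

Let $a\in C$. Write each nonzero $|a(\alpha,x)|$ in its unique nonterminating binary expansion $\sum_{n\ge1}d_n(\alpha,x)2^{-n}$. For given $\alpha,\varepsilon,n$, the row bound shows that at most $2^n$ points $x$ have $a(\alpha,x)$ of sign $\varepsilon$ and $d_n(\alpha,x)=1$. List these points in increasing order, and pad the list to length $2^n$ with $\infty$. These lists define $u\in Y^\Lambda$ with $\Phi(u)=a$.

Thus $C$ is a closed subset of the compact set $\Phi[Y^\Lambda]$, and is compact.

**Step 3: an extreme point well-orders $X$.** By KM, $C$ has an extreme point $a$. Let $S=\{(\alpha,x):a(\alpha,x)\ne0\}$.

In any row or column, only finitely many entries have absolute value at least a given positive number. Order its nonzero entries by decreasing absolute value, breaking ties by the order of $X$ or of $\kappa$. This enumerates them in order type at most $\omega$. Hence $S$ injects into both $\kappa\times\omega$ and $X\times\omega$.

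If every row were nonzero, taking the first listed entry of each row would inject $\kappa$ into $S$, and so into $X\times\omega$. Therefore some row $\alpha$ is zero.

Suppose some column $x$ were also zero. Let $e$ be the matrix with entry $1$ at $(\alpha,x)$ and $0$ elsewhere. Then $a+e$ and $a-e$ both lie in $C$, which contradicts extremality.

So every column is nonzero. Taking the first listed entry of each column injects $X$ into $S$, and hence into $\kappa\times\omega$. Thus $X$ can be well-ordered. ∎
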